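\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb,amsmath}

\title{Flips and minimal models of semi-log-canonical pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sX}{\mathcal{X}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Exc}{\operatorname{Exc}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
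\newtheorem{corollary}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We prove that every semi-log-canonical pair which is projective over a quasi-projective
base has a minimal model program ending with a good minimal model, once flips are allowed
to extract divisors of negative discrepancy and to discard components. The flips come from
a converse of adjunction: every quasi-projective semi-log-canonical pair is a reduced
boundary divisor of a normal log canonical pair.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{intro_section}

A projective log canonical pair with pseudo-effective log canonical divisor has a good
minimal model. For klt pairs of general type this is due to \cite{BCHM}. The general case
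was recently proved in \cite{OAI1} (see also \cite{HJL}). For semi-log-canonical
(\emph{slc}) pairs, the cone and contraction theorems hold \cite{Fjn14}, and abundance
descends from the normalization \cite{FG, HX}. However, the minimal model program
(\emph{MMP}) breaks down in between. Flips in the usual sense need not exist
(\cite[Example 5.4]{Fjn14}, \cite[Examples 4 and 5]{AK}), and the canonical ring of a normal
crossing surface need not be finitely generated \cite{Kol11}.

Positive results are known when the conductor is not seriously involved. Fujita \cite{Fjt}
ran a reducible MMP with scaling for semi-terminal pairs over a birational base, and
obtained semi-terminal modifications in this way. Ambro and Koll\'ar \cite{AK}, Hashizume
\cite{Has} and Landi \cite{Lan} constructed those steps whose exceptional locus contains
no log center lying on the conductor.

This article gives an MMP for \emph{all} slc pairs. The counterexamples force us to widen
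the notion of flip. Let $\varphi\colon X\to Z$ be a $(K_X+\Delta)$-negative contraction.
A \emph{semi-flip} of $\varphi$ is an slc pair $(X^+,\Delta^+)$ with $K_{X^+}+\Delta^+$
ample over $Z$, which contains $X\setminus\Exc(\varphi)$ as a dense open subset and has
strictly larger discrepancies than $(X,\Delta)$ outside this subset
(Definition \ref{flip_dfn}). Usual flips have these properties. What we give up is that
$X^+\to Z$ is small and birational.

We write $R_k(X/U,\Delta)$ for the direct image on $U$ of
$\omega_X^{[k]}(\lfloor k\Delta\rfloor)$, and $\B(K_X+\Delta/U)$ for the relative stable base
locus. Admissible sets are the DCC sets of coefficients which are stable under adjunction
(Definition \ref{adm_dfn}). The coefficients of any $\Delta$ lie in such a set.

\begin{thm}[Main Theorem]\label{mainthm}
Let $(X,\Delta)$ be an slc pair which is projective over a quasi-projective variety $U$.
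Let $\Gamma$ be an admissible set containing the coefficients of $\Delta$, and let
$m\in\Z_{>0}$.
\begin{enumerate}
\item\label{mainthm1}
Every $(K_X+\Delta)$-negative contraction $X\to Z$ over $U$ has a semi-flip
$(X^+,\Delta^+)$ with coefficients in $\Gamma$ such that
\[
R_k(X^+/Z,\Delta^+)=R_k(X/Z,\Delta)\qquad(1\leq k\leq m).
\]
\item\label{mainthm2}
Every sequence of semi-flips over $U$ which starts from $(X,\Delta)$, has coefficients in
$\Gamma$, and is with scaling of an ample divisor, is finite. The scaling is not needed if
$\dim X\leq 3$, or if $\dim X=4$ and $U$ is a point.
\item\label{mainthm3}
A finite sequence of semi-flips over $U$ leads from $(X,\Delta)$ to an slc pair
$(X^{\min},\Delta^{\min})$ with coefficients in $\Gamma$ such that
\begin{enumerate}
\item $K_{X^{\min}}+\Delta^{\min}$ is semiample over $U$,
\item $X\setminus\B(K_X+\Delta/U)$ is unchanged by the sequence and is a dense open subset
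of $X^{\min}$, and all discrepancies strictly increase outside this subset,
\item $R_k(X^{\min}/U,\Delta^{\min})\subset R_k(X/U,\Delta)$ for all $k\geq 1$, with
equality for $k\leq m$.
\end{enumerate}
\end{enumerate}
\end{thm}

Here $X^{\min}$ is empty exactly when $R_k(X/U,\Delta)=0$ for all $k\geq 1$. The
semi-flips are obtained from the following converse of adjunction. No smoothability or
Cohen--Macaulay assumption is made in it, and $X$ need not be $\Q$-Cartier in $\sX$.

\begin{thm}\label{embed_thm}
For any quasi-projective slc pair $(X,\Delta)$, there is a normal quasi-projective variety
$\sX$ containing $X$ as a reduced divisor, and a boundary $\Theta$ on $\sX$, such that
$(\sX,X+\Theta)$ is log canonical and $\Diff_X\Theta=\Delta$. If $X$ is projective, then
$\sX$ can be taken projective.
\end{thm}

Theorem \ref{mainthm} also describes the log canonical algebra
$R(X/U,\Delta):=\sO_U\oplus\bigoplus_{k\geq 1}R_k(X/U,\Delta)$, whether or not it is
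finitely generated.

\begin{corollary}\label{ring_cor}
The algebra $R(X/U,\Delta)$ is the directed union of the finitely generated algebras
$R(X^{\min}/U,\Delta^{\min})$ of the models in Theorem \ref{mainthm} \eqref{mainthm3}, as $m$
varies. It is finitely generated if and only if it equals one of them.
\end{corollary}

\begin{remark}\label{main_rmk}
If $R(X/Z,\Delta)$ is finitely generated and $m\gg 0$, then the semi-flip in
Theorem \ref{mainthm} \eqref{mainthm1} is $\Proj_Z R(X/Z,\Delta)$. Thus for normal $X$ we
recover the usual steps, with a Mori fiber space giving the empty variety. In general
semi-flips are not unique, the bound $k\leq m$ cannot be removed, and new divisors cannot
be avoided (Example \ref{flip_ex}).
\end{remark}

\begin{remark}\label{main_rmk2}
The proofs use the existence of good minimal models for normal pairs of dimension at most
$\dim X+1$ (Theorem \ref{gmm_thm}). We do not prove termination without scaling in all
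dimensions. We show that it follows from the same statement for normal pairs
(Theorem \ref{term_thm}).
\end{remark}

We outline the proofs. Instead of gluing models of the normalization, we place $X$ in a
normal variety of one dimension higher. First we realize a semi-log-resolution of $X$, after
a blow-up, as a Cartier divisor $Y$ in a normal variety. Then we modify this variety so
that the normal bundle of $Y$ becomes very negative. These two steps adapt Koll\'ar's
method of realizing normal crossing varieties as exceptional divisors \cite{Kol12}. The
point for us is that all pluricanonical sections of one given degree then extend from $Y$,
by Serre vanishing alone. This forces the boundary of one log canonical model of the ambient
pair to be $X$ itself, and the boundary of another to give a semi-flip.

Semi-flips are a reducible variant of the sub-MMP steps of \cite{AK} and of Shokurov's
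quasi-flips (see \cite{HM, LMT}). Each of them uses a new ambient variety, so their
termination has to be proved on $X$. For this we use the induction on strata from special
termination \cite{Fjn07}. As in \cite[\S 4]{Fjt}, we finish by decomposing the steps into
an ordinary MMP with scaling.

We work over $\C$. A \emph{variety} is a reduced quasi-projective scheme, possibly
reducible or empty. Boundaries have rational coefficients unless stated otherwise. Results
on normal pairs are applied to each connected component. Our terminology follows
\cite{KM} and \cite{Kol13}.

\section{Preliminaries}\label{prelim_section}

We first define the steps of the program, and then state the results that we quote.

A variety $X$ is \emph{demi-normal} if it is equidimensional, $S_2$, and has at worst double
normal crossings in codimension $1$. Let $\bar X$ be its normalization and
$D_{\bar X}\subset\bar X$ the conductor. Let $\Delta$ be a boundary on $X$ containing no
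component of the conductor, with strict transform $\Delta_{\bar X}$. The pair $(X,\Delta)$ is
\emph{slc} if $K_X+\Delta$ is $\Q$-Cartier and $(\bar X,\Delta_{\bar X}+D_{\bar X})$ is log
canonical (\emph{lc}). A \emph{divisor over $X$} is a prime divisor $E$ over $\bar X$, not
necessarily exceptional, and we set
$a(E,X,\Delta):=a(E,\bar X,\Delta_{\bar X}+D_{\bar X})$. A \emph{stratum} of $(X,\Delta)$ is
an irreducible component of $X$ or the center of a divisor of discrepancy $-1$.

\begin{definition}\label{flip_dfn}
Let $(X,\Delta)$ and $(X',\Delta')$ be slc pairs which are projective over $U$.
\begin{enumerate}
\item A \emph{negative map} $(X,\Delta)\dashrightarrow(X',\Delta')$ over $U$ consists of an
open subset $X^\circ\subset X$, called its \emph{domain}, and an open immersion
$X^\circ\subset X'$ over $U$ with dense image. We require that
$\Delta|_{X^\circ}=\Delta'|_{X^\circ}$, and that
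\[
a(E,X,\Delta)<a(E,X',\Delta')
\]
for every divisor $E$ over $X'$ whose center is disjoint from $X^\circ$.
\item A \emph{$(K_X+\Delta)$-negative contraction} over $U$ is a morphism
$\varphi\colon X\to Z$ of varieties projective over $U$ which is not an isomorphism, such
that $\varphi_*\sO_X=\sO_Z$ and $-(K_X+\Delta)$ is $\varphi$-ample. We write $\Exc(\varphi)$
for the union of its positive-dimensional fibers.
\item A \emph{semi-flip} of $\varphi$ is a negative map
$(X,\Delta)\dashrightarrow(X^+,\Delta^+)$ over $Z$ with domain $X\setminus\Exc(\varphi)$
such that $K_{X^+}+\Delta^+$ is ample over $Z$.
\end{enumerate}
\end{definition}

In (1), a divisor over $X'$ is also a divisor over $X$, and its center on $X$ meets
$X^\circ$ if and only if its center on $X'$ does. A composite of negative maps is a negative
map whose domain is the intersection of the domains. Every stratum of $(X',\Delta')$ meets
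$X^\circ$. A divisor $E$ on $X'$ which is exceptional over $X$ satisfies
$a(E,X,\Delta)<a(E,X',\Delta')\leq 0$, so new divisors appear only over log centers.

\begin{example}\label{flip_ex}
\begin{enumerate}
\item Let $X=C\cup\PP^1$, where a smooth curve $C$ meets $\PP^1$ in a node $p$, and let
$\varphi\colon X\to C$ contract $\PP^1$. The semi-flips of $\varphi$ are the pairs $(C,bp)$
with $0\leq b<1$. We have $R_k(X/C,0)=\omega_C^{\otimes k}((k-1)p)$. Hence $(C,bp)$ has the
same $R_k$ for all $k\leq m$ if and only if $b\geq 1-1/m$. No semi-flip works for all $k$.
\item (cf.\ \cite{Kol11}, \cite[Example 5.4]{Fjn14}.)
Let $X_1,X_2$ be copies of the total space of $\sO_{\PP^1}(-2)$, glued along the zero section
$F$. Let $D_j\subset X_j$ be the fibers over one point of $F$, and glue them to the two
axes of $X_3=\A^2$. The resulting normal crossing surface $X$ has $K_X\cdot F=-1$. Let
$X\to Z$ contract $F$, and let $X_j'$ be the $A_1$-singularity obtained from $X_j$
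$(j=1,2)$. The different on $D_j$ has coefficient $1/2$ when computed on $X_j'$ and
coefficient $1$ when computed on $X_3$. So no semi-flip is finite over $Z$. We obtain a
semi-flip by gluing $X_1'$ and $X_2'$ to the blow-up of $X_3$ at the origin, with
coefficient $1/2$ on the exceptional curve.
\end{enumerate}
\end{example}

\begin{lemma}\label{section_lem}
A negative map $(X,\Delta)\dashrightarrow(X',\Delta')$ over $U$ induces an inclusion
$R(X'/U,\Delta')\subset R(X/U,\Delta)$ compatible with restriction to the domain $X^\circ$.
\end{lemma}

\begin{proof}
Let $s$ be a local section of $R_k(X'/U,\Delta')$, where $k\geq 1$. We regard it as a
rational $k$-canonical form on $X$ which is zero on the components disjoint from
$X^\circ$. Since $X$ is $S_2$, it is enough to check its poles at a codimension $1$ point
$\eta\notin X^\circ$. Let $P\subset\bar X$ be a prime divisor over $\eta$. Either $s$ is
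zero near $P$, or
\[
\ord_P(s)\geq k\,a(P,X',\Delta')>k\,a(P,X,\Delta).
\]
This suffices if $X$ is smooth at $\eta$. If $\eta$ is a node, then $s$ has a pole of order
at most $k-1$ on each branch. Thus $s$ lies in $\omega_X^{\otimes k}$ times the conductor
ideal at $\eta$.
\end{proof}

\begin{definition}\label{adm_dfn}
A set $\Gamma\subset[0,1]\cap\Q$ is \emph{admissible} if it satisfies the descending chain
condition, contains $1$, and contains every number in $[0,1]$ of the form
\[
\frac{r-1+\gamma_1+\dots+\gamma_j}{r}
\qquad(r\geq 1,\ j\geq 0,\ \gamma_1,\dots,\gamma_j\in\Gamma).
\]
In particular $0,1/2\in\Gamma$. For any $d\in\Z_{>0}$, the set
$\{1-j/(dr)\mid 0\leq j\leq d,\ r\geq 1\}$ is admissible and contains
$\frac1d\Z\cap[0,1]$.
\end{definition}

\begin{remark}[Adjunction]\label{adj_rmk}
We use the following facts from \cite[Chapter 4]{Kol13} and \cite[Chapter 16]{utah}. Let
$(\sX,S+\Theta)$ be a normal lc pair with $S$ reduced and with the coefficients of $\Theta$
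in an admissible set $\Gamma$. Then $S$ has double normal crossings in codimension $1$.
On its demi-normalization (that is, $S_2$-ification) $S^d$, the pair
$(S^d,\Diff_{S^d}\Theta)$ is slc and has coefficients in $\Gamma$. The Poincar\'e residue
identifies its log canonical divisor with the pullback of $K_{\sX}+S+\Theta$.

Let $(\sX',S'+\Theta')$ be another such pair, birational to the first. On a common log
resolution $\alpha\colon\sW\to\sX$, $\beta\colon\sW\to\sX'$, write
\[
\alpha^*(K_{\sX}+S+\Theta)=\beta^*(K_{\sX'}+S'+\Theta')+G.
\]
Let $Q\subset\sW$ be the strict transform both of a component of $S$ and of a component of
$S'$. Then $Q\not\subset\Supp G$, and for every divisor $E$ over $Q$ we have
\begin{equation}\label{adj_eq}
a(E,S'^d,\Diff\Theta')-a(E,S^d,\Diff\Theta)=\ord_E(G|_Q).
\end{equation}
By iterated adjunction, a stratum $T$ of a dlt pair with coefficients in $\Gamma$ carries
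a dlt pair $(T,B_T)$ with coefficients in $\Gamma$. Its strata are the original strata
contained in $T$. Formula \eqref{adj_eq} also holds for corresponding strata of two dlt
pairs, if $\alpha$ and $\beta$ are isomorphisms over their generic points.
\end{remark}

\begin{thm}[{\cite[Theorem 11.1]{OAI1}, \cite[Theorem 1.1]{HJL}}]\label{gmm_thm}
Let $(X,B)$ be a normal lc pair with an $\R$-boundary, projective over $U$. If $K_X+B$ is
pseudo-effective over $U$, then $(X,B)$ has a good minimal model over $U$. If $K_X+B$ is
nef over $U$, then it is semiample over $U$.
\end{thm}

In particular, if $B$ is rational and $X\to U$ is generically finite onto its image, then
$(X,B)$ has an lc model over $U$. By \cite[Theorem 2]{HX}, the log canonical divisor of
an slc pair is semiample over $U$ if its pullback to the normalization is. So the last
assertion of Theorem \ref{gmm_thm} holds for slc pairs.

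\begin{thm}[{\cite[Theorem 4.1]{Bir}}]\label{birkar_thm}
Let $(X,B)$ be a $\Q$-factorial dlt pair, projective over $U$. Let $C\geq 0$ be such that
$(X,B+C)$ is lc and $K_X+B+C$ is nef over $U$. There is no infinite $(K_X+B)$-MMP over $U$
with scaling of $C$ whose scaling numbers $c_j$ and their limit $c$ satisfy the following:
$c\neq c_j$ for all $j$, and $(X,B+cC)$ has a minimal model over $U$. Moreover, if $(X,B)$ has
a minimal model over $U$, then every MMP over $U$ with ample scaling terminates.
\end{thm}

\begin{thm}[{\cite[Theorems 1.15 and 1.19]{Fjn14}}]\label{fujino_thm}
Let $(X,\Delta)$ be an slc pair, projective over $U$, such that $K_X+\Delta$ is not nef over
$U$. Let $A$ be a $\Q$-Cartier $\Q$-divisor which is ample over $U$. Then the least $c$ such
that $K_X+\Delta+cA$ is nef over $U$ is rational, and $K_X+\Delta+cA$ is semiample over $U$.
\end{thm}

\section{Ambient pairs and semi-flips}\label{flip_section}

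This section proves Theorem \ref{embed_thm} and Theorem \ref{mainthm} \eqref{mainthm1}.
Let $(X,\Delta)$ be an slc pair of dimension $n\geq 1$ with coefficients in an admissible set
$\Gamma$, and let $\pi\colon X\to U$ be projective. We fix a closed embedding of $U$ in an
open subset $U'$ of a projective space, and a closed embedding $X\subset U'\times\PP^N$ over
$U'$. We say that a birational morphism to $X$ is an \emph{isomorphism in codimension $1$
over $X$} if it is an isomorphism over an open subset whose complement has codimension at
least $2$.

\begin{lemma}\label{resol_lem}
There are a projective birational morphism $f_1\colon Y_1\to X$, effective Cartier
divisors $C_j$ on $Y_1$ and numbers $\gamma_j\in\Gamma$ with the following properties.
The variety $Y_1$ is a local complete intersection, and $f_1$ is an isomorphism in
codimension $1$ over $X$. The pair $(Y_1,\Delta_1:=\sum\gamma_jC_j)$ is slc, and
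\[
K_{Y_1}+\Delta_1=f_1^*(K_X+\Delta)+F_1
\]
with $F_1$ effective and exceptional.
\end{lemma}

\begin{proof}
Take a semi-log-resolution $f_1$ as in \cite[\S 4.1]{Fjt} (see \cite[\S 10.4]{Kol13}). Thus
$Y_1$ has only smooth, double normal crossing and pinch points. The morphism $f_1$ is an
isomorphism in codimension $1$ over $X$ and at the generic points of the conductor
$D\subset Y_1$. The strict transform of $\Delta$ is disjoint from $D$. Finally,
$\bar Y_1\to\bar X$ is a log resolution of $(\bar X,\Delta_{\bar X}+D_{\bar X})$. The conductor
$\bar D\subset\bar Y_1$ is smooth and has an involution $\tau$ with quotient $D$. A function
on $\bar Y_1$ descends to $Y_1$ if and only if its restriction to $\bar D$ is
$\tau$-invariant.

Write $K_{Y_1}+\Xi=f_1^*(K_X+\Delta)$. Let $E$ be the sum of the exceptional prime divisors
with positive coefficient in $\Xi$, and let $\bar E\subset\bar Y_1$ be its strict transform.
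Since $\Xi$ is $\Q$-Cartier, its pullback to $\bar D$ is $\tau$-invariant. By the simple
normal crossing condition, $\bar E|_{\bar D}$ is the reduced support of the positive part
of this pullback. So $\bar E|_{\bar D}$ is $\tau$-invariant.

Let $e$ be an equation of $\bar E$ in the semi-local ring of $\bar Y_1$ over a point of $D$.
Then $\tau^*(e|_{\bar D})=(we)|_{\bar D}$ for a unit $w$ of this ring. The restriction of
$we^2$ to $\bar D$ is $\tau$-invariant, so $2E$ is Cartier on $Y_1$. The divisor
$\Delta_1:=(f_1)^{-1}_*\Delta+\frac12(2E)$ has the required properties.
\end{proof}

\begin{lemma}\label{divisor_lem}
There are a normal local complete intersection variety $W$, projective over
$U'\times\PP^N$, a reduced Cartier divisor $Y\subset W$, and effective Cartier divisors
$C_j^W$ on $W$ containing no component of $Y$, with the following properties. Set
$\Theta_W:=\sum\gamma_jC_j^W$ and $\Delta_Y:=\Theta_W|_Y$.
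\begin{enumerate}
\item The morphism $Y\to U'\times\PP^N$ factors through a birational morphism
$f\colon Y\to X$ which is an isomorphism in codimension $1$ over $X$.
\item The pair $(Y,\Delta_Y)$ is slc, and $K_Y+\Delta_Y=f^*(K_X+\Delta)+F$ with $F$
effective, $\Q$-Cartier and exceptional.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $\sO_{Y_1}(C_j)$ is a difference of very ample sheaves. So we can embed $Y_1$, over
$U'\times\PP^N$, as a closed subvariety of the product of $U'\times\PP^N$ with some
projective spaces, in such a way that each $\sO_{Y_1}(C_j)$ extends to a line bundle $N_j$.
Let $P$ be the fiber product of the projective completions of the $N_j$. The sections
defining the $C_j$ lift the embedding to a closed embedding $Y_1\subset P$. The zero
section of $N_j$ gives a divisor $C_j^P$ on the smooth variety $P$ with
$C_j^P|_{Y_1}=C_j$. We may assume that $c:=\dim P-n\geq 2$.

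Let $I$ be the ideal of $Y_1$ in $P$, and let $\tilde P\to P$ be its blow-up. The embedding
is regular, so $\tilde P$ is a local complete intersection. Choose a line bundle $A$ on
$P$ and a finite-dimensional space of sections generating $I\otimes A$. It gives a base
point free linear system on $\tilde P$. The exceptional divisor is the
$\PP^{c-1}$-bundle $\PP(\sE)\to Y_1$, where $\sE:=(I/I^2)\otimes A$.

Let $W\subset\tilde P$ be the intersection of $c-1$ general members of the system. Let
$Y:=W\cap\PP(\sE)$, with projection $\mu\colon Y\to Y_1$, and let $C_j^W$ be the pullback of
$C_j^P$. By Bertini's theorem, $W\setminus Y$ is smooth and $(Y,\Delta_Y=\mu^*\Delta_1)$ is
slc. Since $Y$ is Cartier in $W$, the variety $W$ is smooth at the smooth points of $Y$.
It is Cohen--Macaulay, hence normal.

The fibers of $\mu$ are linear spaces. The fiber is $\PP^k$ at the points where the
$c-1$ sections of $\sE$ span a space of dimension $c-1-k$. Since the sections are general,
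this locus has codimension at least $k(k+1)$ in $Y_1$. Hence $\mu$ is an isomorphism outside
a closed subset $\Sigma\subset Y_1$ of codimension at least $2$, and no component of $Y$
lies over $\Sigma$. Set $f:=f_1\circ\mu$.

Let $\sK$ be the kernel of $\mu^*\sE\to\sO_{\PP(\sE)}(1)|_Y$. Adjunction gives
\[
\omega_Y\simeq\mu^*(\omega_{Y_1}\otimes\det\sE)\otimes\sO_{\PP(\sE)}(-1)|_Y
\simeq\mu^*\omega_{Y_1}\otimes\det\sK.
\]
Our $c-1$ sections lie in $\sK$. Their wedge product defines an effective Cartier divisor
$F_2$ lying over $\Sigma$, with $\omega_Y\simeq\mu^*\omega_{Y_1}(F_2)$. Over
$Y_1\setminus\Sigma$ this isomorphism differs from the natural one by a unit, which extends
to $Y_1$ by the $S_2$ property. Thus $K_Y=\mu^*K_{Y_1}+F_2$, and we set
$F:=\mu^*F_1+F_2$.
\end{proof}

The next lemma changes the normal bundle of $Y$ without changing $Y$.

\begin{lemma}\label{twist_lem}
Let $M_0,M_1$ be line bundles on $W$. There are a normal variety $\sY$, a birational
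morphism $\sigma\colon\sY\to W$, a variety $V$ over $U'$ with a section $U'\subset V$, and a
projective morphism $p\colon\sY\to V$ over $U'$, with the following properties.
\begin{enumerate}
\item\label{twist1} The inclusion $Y\subset W$ lifts to an embedding of $Y$ as a Cartier
divisor in $\sY$, and $\omega_{\sY}(Y)\simeq\sigma^*(\omega_W(Y))$.
\item\label{twist2} We have $p^{-1}(U')=Y$ as sets, and $p$ is finite over $V\setminus U'$.
\item\label{twist3} Over any affine open subset of $U'$, every section of $M_i|_Y$ extends
to a section of $\sigma^*M_i$, for $i=0,1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\rho\colon W\to U'$ be the projection. Choose an ample line bundle $L$ on $W$ such that
$L(Y)$ is very ample and $R^1\rho_*(M_i\otimes L)=0$ for $i=0,1$. Set
\[
\mathbb{L}:=\Spec_W\bigoplus_{j\geq 0}L^{\otimes j},\qquad
V:=\Spec_{U'}\Bigl(\sO_{U'}\oplus\bigoplus_{j\geq 1}\rho_*L^{\otimes j}\Bigr).
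\]
Thus $\mathbb{L}$ is the total space of $L^{-1}$, and $V$ is a relative cone with vertex
section $U'$. The morphism $\mathbb{L}\to V$ is projective. It is finite over
$V\setminus U'$, and the preimage of $U'$ is the zero section.

Let $u$ be the tautological section of the pullback of $L^{-1}$ to $\mathbb{L}$. Let
$t\in H^0(W,\sO_W(Y))$ define $Y$, and let $g\in H^0(W,L(Y))$ define a general hyperplane
section. We set
\[
\sY:=(t=gu)\subset\mathbb{L},
\]
with the induced morphisms $\sigma$ and $p$. This is a local complete intersection of pure
dimension $n+1$. Over $(g\neq 0)$ it is isomorphic to $W$. The locus $(g=0)\subset\sY$ is
a line bundle over $(g=t=0)\subset W$, so it has dimension $n$. At its general points $W$ is
smooth and $t,g$ are part of a coordinate system, so $\sY$ is smooth there. Hence $\sY$ is
normal and $\sigma$ is birational.

The divisor $(u=0)\subset\sY$ is $Y$, so $\sO_{\sY}(Y)\simeq\sigma^*L^{-1}$. By adjunction,
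$\omega_{\sY}\simeq\sigma^*(\omega_W(Y)\otimes L)$. This gives \eqref{twist1} and
\eqref{twist2}.

Let $s$ be a section of $M_i|_Y$ over an affine open subset of $U'$. By the choice of $L$,
the section $s\cdot g|_Y$ extends to a section $\tilde s$ of $M_i\otimes L(Y)$. Locally on
$W$ we have $\tilde s=s_1g+s_2t$, where $s_1$ lifts $s$. On $\sY$ this becomes
$\tilde s=g(s_1+s_2u)$. Hence $\tilde s/g$ is a regular section of $\sigma^*M_i$, and it
restricts to $s$ on $Y$.
\end{proof}

\begin{proposition}\label{ambient_prop}
For every sufficiently divisible $r\in\Z_{>0}$, there are a variety $V$ containing $U$ as a
closed subvariety, a normal lc pair $(\sX,X+\Theta)$ containing $X$ as a reduced divisor,
and a projective morphism $\sX\to V$ which extends $\pi$ and is generically finite onto its
image, with the following properties.
\begin{enumerate}
\item\label{amb1} $\Diff_X\Theta=\Delta$. The coefficients of $\Theta$ lie in
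$\Gamma\cap\frac1r\Z$.
\item\label{amb2} If $z\in U$ and $\pi^{-1}(z)$ is finite, then $K_{\sX}+X+\Theta$ is ample
over a neighborhood of $z$ in $V$.
\item\label{amb3} Locally over $V$, every section of $\sO_X(r(K_X+\Delta))$ is, at the
generic points of $X$, the residue of a section of $\sO_{\sX}(r(K_{\sX}+X+\Theta))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $r$ such that $r(K_X+\Delta)$ is Cartier and all $r\gamma_j$ are integers. Take $l$ such
that $\sO_X(r(K_X+\Delta))\otimes\sO_{\PP^N}(l)$ is generated over $U$. Apply
Lemma \ref{twist_lem} to
\[
M_0:=\sO_W(r(K_W+Y+\Theta_W)),\qquad M_1:=M_0\otimes\sO_{\PP^N}(l),
\]
and set $\Theta_{\sY}:=\sigma^*\Theta_W$. Then
$\sigma^*M_0\simeq\sO_{\sY}(r(K_{\sY}+Y+\Theta_{\sY}))$ and $\Theta_{\sY}|_Y=\Delta_Y$. By
inversion of adjunction \cite[Theorem 4.9]{Kol13}, the pair $(\sY,Y+\Theta_{\sY})$ is lc
near $Y=p^{-1}(U')$. We shrink $V$ around $U'$ so that it is lc everywhere. Its coefficients
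are then at most $1$ and are sums of elements of $\Gamma$, so they lie in $\Gamma$.

The morphism $\sY\to V\times\PP^N$ is projective and generically finite onto its image.
Its restriction to $Y$ is $f$ followed by $X\subset U'\times\PP^N\subset V\times\PP^N$.
By Theorem \ref{gmm_thm}, the pair $(\sY,Y+\Theta_{\sY})$ has an lc model
$(\sX,S+\Theta)$ over $V\times\PP^N$, where $S$ is the strict transform of $Y$.

Let $X^1\subset X$ be the open set over which $f$ is an isomorphism. The fiber of
$\sY\to V\times\PP^N$ over $x\in X$ is $f^{-1}(x)$. So this morphism is finite over a
neighborhood of $X^1$, and $\sX=\sY$ there. In particular, no component of $Y$ is
contracted, and we obtain a projective birational morphism $S\to X$ which is an isomorphism
over $X^1$.

\begin{claim}\label{boundary_claim}
The morphism $S\to X$ is an isomorphism.
\end{claim}

\begin{proof}[Proof of Claim \ref{boundary_claim}]
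Take a common log resolution $\alpha\colon\sW\to\sY$, $\beta\colon\sW\to\sX$ on which the
strict transform $Q$ of $Y$ is smooth. We have
\[
\alpha^*(K_{\sY}+Y+\Theta_{\sY})=\beta^*(K_{\sX}+S+\Theta)+G,
\]
where $G$ is effective and $\beta$-exceptional. Hence the pullback to $\sW$ of any section of
$\sigma^*M_1$, defined over an open subset of $V$, vanishes along $rG$.

Let $F_Q$ be the pullback of $F$ to $Q$. By the choice of $l$, the sections of $M_1|_Y$ which
come from $X$ have base scheme exactly $rF$. They extend to $\sY$ by
Lemma \ref{twist_lem} \eqref{twist3}. Therefore $G|_Q\leq F_Q$. Writing $h\colon Q\to X$ for
the natural morphism, we get
\[
0\leq F_Q-G|_Q\sim_{\Q}\beta^*(K_{\sX}+S+\Theta)|_Q-h^*(K_X+\Delta).
\]
This divisor is exceptional and nef over $\bar X$. By the negativity lemma
\cite[Lemma 3.39]{KM}, it is zero. Thus $(K_{\sX}+S+\Theta)|_S$ is both ample and
numerically trivial over $X$, and $S\to X$ is finite. It is birational and an isomorphism over
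$X^1$, and $X$ is $S_2$. So it is an isomorphism.
\end{proof}

We identify $S$ with $X$. The divisors $\Diff_X\Theta$ and $\Delta$ agree on $X^1$, hence
everywhere. This proves \eqref{amb1}. The fiber of $\sX\to V$ over $z\in U$ has image
$\pi^{-1}(z)$ in $V\times\PP^N$. Since $K_{\sX}+X+\Theta$ is ample over $V\times\PP^N$ and
ampleness is an open condition, we get \eqref{amb2}. For \eqref{amb3}, we pull a section back
to $Y$, extend it to a section of $\sigma^*M_0$, and push it forward by the birational
contraction $\sY\dashrightarrow\sX$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embed_thm}]
The case $\dim X=0$ is trivial. Otherwise apply Proposition \ref{ambient_prop} with $U=X$.
If $X$ is projective, take a normal projective closure $\sX'$ of $\sX$. On a log resolution,
consider the strict transform of the closure of $X+\Theta$ plus the reduced exceptional
divisor. The lc model of this pair over $\sX'$ is projective. It contains $\sX$ as an open
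subset, and $X$ is closed in it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm} \eqref{mainthm1}]
Let $\varphi\colon X\to Z$ be the contraction, and set
$X^\circ:=X\setminus\Exc(\varphi)$. Apply Proposition \ref{ambient_prop} to $\varphi$, with
$r$ divisible by $m!$. Let $(\sX^+,S^+ +\Theta^+)$ be the lc model of $(\sX,X+\Theta)$ over
$V$, where $S^+$ is the push-forward of the divisor $X$. Let $X^+$ be the demi-normalization
of $S^+$, and set $\Delta^+:=\Diff_{X^+}\Theta^+$. By Remark \ref{adj_rmk}, the pair
$(X^+,\Delta^+)$ is slc and has coefficients in $\Gamma$. It is projective over $Z$, and
$K_{X^+}+\Delta^+$ is ample over $Z$. By Proposition \ref{ambient_prop} \eqref{amb2}, the map
$\sX\dashrightarrow\sX^+$ is an isomorphism near $X^\circ$.

On a common log resolution $\alpha\colon\sW\to\sX$, $\beta\colon\sW\to\sX^+$, write
\[
\alpha^*(K_{\sX}+X+\Theta)=\beta^*(K_{\sX^+}+S^+ +\Theta^+)+G.
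\]
The divisor $G$ is effective and $\beta$-exceptional, and its support is the preimage of
$\B(K_{\sX}+X+\Theta/V)$. Every point of $\Exc(\varphi)$ lies on a $(K_X+\Delta)$-negative curve
contracted by $\varphi$. Hence
\[
\alpha^{-1}(\Exc(\varphi))\subset\Supp G.
\]
It follows that the components of $X$ contained in $\Exc(\varphi)$ are contracted, so
$X^\circ$ is dense in $X^+$. By \eqref{adj_eq}, it also follows that
$a(E,X,\Delta)<a(E,X^+,\Delta^+)$ for every divisor $E$ over $X^+$ whose center is disjoint
from $X^\circ$. Thus we have a semi-flip.

By Lemma \ref{section_lem}, $R_k(X^+/Z,\Delta^+)\subset R_k(X/Z,\Delta)$. Conversely, let $s$
be a local section of $R_k(X/Z,\Delta)$, where $k\leq m$. By
Proposition \ref{ambient_prop} \eqref{amb3}, $s^{r/k}$ is locally the residue of a section on
$\sX$, and hence of a section on $\sX^+$. A suitable power of the latter restricts to a section
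of a Cartier multiple of $K_{X^+}+\Delta^+$, which agrees with a power of $s$ on $X^\circ$. So
the poles of $s$ along $X^+\setminus X^\circ$ are bounded by $k\Delta^+$. The generic points
of the conductor of $X^+$ lie in $X^\circ$, because its components are strata. Therefore $s$
is a local section of $R_k(X^+/Z,\Delta^+)$.
\end{proof}

\section{Minimal models}\label{min_section}

It remains to prove Theorem \ref{mainthm} \eqref{mainthm2} and \eqref{mainthm3}. Let
$(X,\Delta)$, $U$ and $\Gamma$ be as in that theorem, and set $n:=\dim X$. A \emph{sequence of
semi-flips over $U$} consists of diagrams
\[
X_i\xrightarrow{\varphi_i}Z_i\xleftarrow{\varphi_i^+}X_{i+1}\qquad(i\geq 0)
\]
over $U$, where $(X_0,\Delta_0)=(X,\Delta)$, the morphism $\varphi_i$ is a
$(K_{X_i}+\Delta_i)$-negative contraction, and $(X_{i+1},\Delta_{i+1})$ is a semi-flip of
$\varphi_i$. We set $N_i:=\Exc(\varphi_i)\neq\emptyset$.

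\subsection{The program with scaling}\label{step1}

Let $H_0$ be a $\Q$-Cartier $\Q$-divisor on $X$ such that $H_0$ and $K_X+\Delta+H_0$ are ample
over $U$. Suppose that we have constructed $(X_i,\Delta_i)$ and a $\Q$-Cartier class $H_i$
such that
\[
D_i(t):=K_{X_i}+\Delta_i+tH_i
\]
is ample over $U$ for some rational number $t=t_i>0$. We start with $t_0=1$.

If $K_{X_i}+\Delta_i$ is nef over $U$, the program stops. Otherwise, let
$\lambda_i\in(0,t_i)$ be the least positive number such that $D_i(\lambda_i)$ is nef over $U$.
By Theorem \ref{fujino_thm}, $\lambda_i$ is rational, and
$D_i(\lambda_i)\sim_{\Q}\varphi_i^*A_i$ for a contraction $\varphi_i\colon X_i\to Z_i$ and a
class $A_i$ which is ample over $U$. The contraction $\varphi_i$ is
$(K_{X_i}+\Delta_i)$-negative. As in \cite{AK}, it contracts a whole extremal face. We take
any semi-flip $(X_{i+1},\Delta_{i+1})$ of $\varphi_i$, and define $H_{i+1}$ by
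\begin{equation}\label{scale_eq}
D_{i+1}(\lambda_i)\sim_{\Q}(\varphi_i^+)^*A_i.
\end{equation}
Then
\[
D_{i+1}(t)\sim_{\Q}\frac{t}{\lambda_i}(\varphi_i^+)^*A_i+
\Bigl(1-\frac{t}{\lambda_i}\Bigr)(K_{X_{i+1}}+\Delta_{i+1})
\]
is ample over $U$ for rational $t$ slightly smaller than $\lambda_i$. So the construction
continues, and $\lambda_0>\lambda_1>\cdots>0$. We call the result a sequence of semi-flips
\emph{with scaling of $H_0$}.

\begin{thm}\label{term_thm}
A sequence of semi-flips over $U$ with all coefficients in $\Gamma$ is finite in each of the
following cases.
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}
\item\label{term_a} It is with scaling of an ample divisor.
\item\label{term_b} Every MMP over $U$ terminates for $\Q$-factorial dlt pairs of dimension at
most $n$ which are projective over $U$.
\end{enumerate}
\end{thm}

The proof occupies Sections \ref{step2}--\ref{step4}. We assume there that the sequence is
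infinite.

\subsection{Passing to dlt models}\label{step2}

The strata of $(X_{i+1},\Delta_{i+1})$ correspond bijectively to the strata of
$(X_i,\Delta_i)$ which are not contained in $N_i$. There are finitely many strata. After
discarding finitely many steps, we may therefore assume that no $N_i$ contains a stratum.

\begin{claim}\label{dlt_claim}
There are $\Q$-factorial dlt pairs $(Y_i,B_i)$ with coefficients in $\Gamma$, and crepant
projective birational morphisms from them to the normalizations of the $(X_i,\Delta_i)$,
such that $Y_0\dashrightarrow Y_i$ is an isomorphism at the generic point of every stratum
of either pair.
\end{claim}

\begin{proof}[Proof of Claim \ref{dlt_claim}]
Let $(Y_0,B_0)$ be a $\Q$-factorial dlt blow-up of the normalization of $(X_0,\Delta_0)$. Fix
$i$. Let $Y^\circ\subset Y_0$ be the part of the simple normal crossing locus which lies over
the domain of $X_0\dashrightarrow X_i$. It contains the generic points of all strata of
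$(Y_0,B_0)$.

Choose a smooth variety $Y'$, projective and birational over $\bar X_i$, which contains
$Y^\circ$ as an open subset. Let $B'$ be the strict transform of the boundary of $\bar X_i$
(including the conductor) plus all exceptional prime divisors. We can arrange that $B'$ has
simple normal crossing support. Then $K_{Y'}+B'$ is the pullback of $K_{X_i}+\Delta_i$ plus
an effective exceptional divisor $F'$, and $\Supp F'$ is disjoint from $Y^\circ$.

By Theorems \ref{gmm_thm} and \ref{birkar_thm}, an MMP for $(Y',B')$ over $\bar X_i$ ends with
a minimal model $(Y_i,B_i)$. This MMP is an isomorphism outside $\Supp F'$, and it contracts
$F'$ by the negativity lemma. So $(Y_i,B_i)$ is crepant over $\bar X_i$ and contains
$Y^\circ$. A divisor of discrepancy $-1$ for $(X_i,\Delta_i)$ also has discrepancy $-1$ for
$(X_0,\Delta_0)$. Hence every stratum of $(Y_i,B_i)$ meets $Y^\circ$.
\end{proof}

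Let $T_0$ be a stratum of $(Y_0,B_0)$. Let $(T_i,B_{T_i})$ be the dlt pair on the
corresponding stratum of $(Y_i,B_i)$, and let $g_i\colon T_i\to X_i$ be the natural
morphism. By Remark \ref{adj_rmk}, $B_{T_i}$ has coefficients in $\Gamma$, and
\[
K_{T_i}+B_{T_i}\sim_{\Q}g_i^*(K_{X_i}+\Delta_i).
\]
Take a common log resolution of $Y_i$ and $Y_{i+1}$ which is an isomorphism over the
generic point of the stratum. On it, the pullback of $K_{Y_i}+B_i$ minus the pullback of
$K_{Y_{i+1}}+B_{i+1}$ is effective. Its support is exactly the preimage of $N_i$, as one sees
by applying Definition \ref{flip_dfn} to the blow-ups of closed points. Let $G_i$ be its
restriction to the strict transform of $T_i$. By \eqref{adj_eq},
\begin{equation}\label{stratum_eq}
a(E,T_{i+1},B_{T_{i+1}})-a(E,T_i,B_{T_i})=\ord_E G_i\geq 0
\end{equation}
for every divisor $E$ over $T_i$. The inequality is strict if and only if $g_i$ maps the
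center of $E$ into $N_i$.

We shall prove the following statement by induction on $\dim T_0$:
\begin{equation}\label{goal_eq}
g_i(T_i)\cap N_i=\emptyset\qquad\text{for all }i\gg 0.
\end{equation}
Applied to the components of $Y_0$, it gives $N_i=\emptyset$ for $i\gg 0$, which is the desired
contradiction. If $T_0$ is a point, then $g_i(T_i)$ is a stratum of $(X_i,\Delta_i)$ and
\eqref{goal_eq} is clear. So we assume that $\dim T_0>0$, and that \eqref{goal_eq} holds for
$i\geq i_0$ for all strata properly contained in $T_0$.

\subsection{Decomposing the steps on a stratum}\label{step3}

\begin{claim}\label{stable_claim}
There is $i_1\geq i_0$ such that, for all $i\geq i_1$, the divisor $G_i$ is exceptional over
$T_{i+1}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{stable_claim}]
Write $a_i(E):=a(E,T_i,B_{T_i})$. This sequence is nondecreasing in $i$. For $i\geq i_0$, the
closed set $g_i(\lfloor B_{T_i}\rfloor)$ is disjoint from $N_i$. It is proper over $U$, so the
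open immersion $X_i\setminus N_i\subset X_{i+1}$ identifies it with
$g_{i+1}(\lfloor B_{T_{i+1}}\rfloor)$. By \eqref{stratum_eq}, if the center of $E$ on $T_{i_0}$
lies in $\lfloor B_{T_{i_0}}\rfloor$, then $a_i(E)$ is constant for $i\geq i_0$.

Let $\mathcal{S}$ be the set of divisors $E$ such that, for some $i>i_0$, $E$ is a prime
divisor on $T_i$ and $a_i(E)\neq a_{i_0}(E)$. Such an $E$ satisfies
$a_{i_0}(E)<a_i(E)\leq 0$, and its center meets the klt locus
$T_{i_0}\setminus\lfloor B_{T_{i_0}}\rfloor$. Hence $\mathcal{S}$ is finite by
\cite[Proposition 2.36]{KM}.

Suppose that $E\in\mathcal{S}$ is a divisor on infinitely many $T_i$. For these $i$, the numbers
$-a_i(E)$ form a nonincreasing sequence in $\Gamma$. So $a_i(E)$ is eventually constant.
Consequently there is $i_1$ such that $a_i(E)=a_{i+1}(E)$ whenever $i\geq i_1$ and $E$ is a
prime divisor on $T_{i+1}$.
\end{proof}

\begin{claim}\label{lift_claim}
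For $i\geq i_1$ there are $\Q$-factorial dlt pairs $(T_i',B_i')$ with the following
properties.
\begin{enumerate}
\item The pair $(T_i',B_i')$ is crepant birational to $(T_i,B_{T_i})$, and $g_i$ induces a
projective morphism $g_i'\colon T_i'\to X_i$.
\item The map $T_i'\dashrightarrow T_{i+1}'$ is a finite, possibly empty, sequence of steps of
a $(K_{T_i'}+B_i')$-MMP over $Z_i$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof of Claim \ref{lift_claim}]
Let $(T'_{i_1},B'_{i_1})$ be a $\Q$-factorial dlt blow-up of $(T_{i_1},B_{T_{i_1}})$. Suppose that
$(T_i',B_i')$ has been constructed. On a common resolution, omitting pullbacks, we have
\[
K_{T_i'}+B_i'=K_{T_{i+1}}+B_{T_{i+1}}+G_i.
\]
Here $K_{T_{i+1}}+B_{T_{i+1}}$ is nef over $Z_i$. So $K_{T_i'}+B_i'$ is pseudo-effective over
$Z_i$. By Theorems \ref{gmm_thm} and \ref{birkar_thm}, an MMP over $Z_i$ ends with a minimal
model $(T'_{i+1},B'_{i+1})$. On a common resolution we have
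\[
K_{T_i'}+B_i'=K_{T'_{i+1}}+B'_{i+1}+G_i',
\]
with $G_i'$ effective and exceptional over $T'_{i+1}$. The negativity lemma over $T'_{i+1}$
gives $G_i\geq G_i'$. By Claim \ref{stable_claim}, the negativity lemma over $T_{i+1}$ gives
$G_i'\geq G_i$. Hence $(T'_{i+1},B'_{i+1})$ and $(T_{i+1},B_{T_{i+1}})$ are crepant birational.

Finally, consider a curve on the common resolution which is contracted to a point of
$T'_{i+1}$. It lies over a point of $Z_i$, and $K_{X_{i+1}}+\Delta_{i+1}$ has degree zero on
it. This divisor is ample over $Z_i$, so the curve is contracted to a point of $X_{i+1}$. By
the rigidity lemma, $T'_{i+1}\dashrightarrow X_{i+1}$ is a morphism.
\end{proof}

\subsection{Termination}\label{step4}

An extremal ray over $Z_i$ is also extremal over $U$. Hence the steps in
Claim \ref{lift_claim} form a single $(K_{T'_{i_1}}+B'_{i_1})$-MMP over $U$:
\begin{equation}\label{mmp_eq}
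T'_{i_1}\dashrightarrow T'_{i_1+1}\dashrightarrow T'_{i_1+2}\dashrightarrow\cdots.
\end{equation}
We show that it has only finitely many steps. In case \eqref{term_b} this is the assumption.

In case \eqref{term_a}, choose a rational number $\theta>\lambda_{i_1}$ such that
$D_{i_1}(\theta)$ is ample over $U$, and set $c_i:=\lambda_i/(\theta-\lambda_i)$. Then
\[
D_i(t)=\Bigl(1-\frac{t}{\theta}\Bigr)
\Bigl(K_{X_i}+\Delta_i+\frac{t}{\theta-t}D_i(\theta)\Bigr)\qquad(0\leq t<\theta).
\]
Take a general effective $\Q$-divisor $C\sim_{\Q,U}(g'_{i_1})^*D_{i_1}(\theta)$ such that
$(T'_{i_1},B'_{i_1}+c_{i_1}C)$ is lc. Let $C_i$ be its push-forward to $T_i'$.

We check by induction that $C_i\sim_{\Q,U}(g_i')^*D_i(\theta)$. If this holds for $i$, then
$K_{T_i'}+B_i'+c_iC_i$ is, up to $\sim_{\Q,U}$, the pullback of
$(1-\lambda_i/\theta)^{-1}A_i$ from $Z_i$. The same is then true of its push-forward to every
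model between $T_i'$ and $T'_{i+1}$. By \eqref{scale_eq}, we get
\[
K_{T'_{i+1}}+B'_{i+1}+c_iC_{i+1}\sim_{\Q,U}
(g'_{i+1})^*\bigl(K_{X_{i+1}}+\Delta_{i+1}+c_iD_{i+1}(\theta)\bigr).
\]
Subtracting the log canonical divisors gives the assertion for $i+1$.

On each model between $T_i'$ and $T'_{i+1}$, the push-forward of $K_{T_i'}+B_i'+c_iC_i$ is
therefore nef over $U$ and trivial on the contracted ray. Thus \eqref{mmp_eq} is an MMP with
scaling of $C$, and the scaling number of these steps is $c_i$. The $c_i$ decrease strictly,
so their limit $c$ differs from each of them. Each $K_{T'_{i_1}}+B'_{i_1}+c_iC$ is
pseudo-effective over $U$, hence so is $K_{T'_{i_1}}+B'_{i_1}+cC$. By Theorem \ref{gmm_thm},
the pair $(T'_{i_1},B'_{i_1}+cC)$ has a minimal model over $U$. Theorem \ref{birkar_thm},
applied with the scaling divisor $c_{i_1}C$, shows that \eqref{mmp_eq} has finitely many
steps.

In both cases we obtain $(T_i',B_i')=(T'_{i+1},B'_{i+1})$, and so $G_i=0$, for $i\gg 0$. The
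support of $G_i$ is the preimage of $g_i(T_i)\cap N_i$. This proves \eqref{goal_eq}, and hence
Theorem \ref{term_thm}.

\subsection{Conclusion}\label{step5}

The assumption in Theorem \ref{term_thm} \eqref{term_b} holds for $n\leq 3$ by \cite{Sho}. For
$n=4$ and $U$ a point it holds by \cite{OAI2}, where it is shown that every MMP for a
projective lc fourfold with rational boundary terminates. This proves
Theorem \ref{mainthm} \eqref{mainthm2}.

\begin{proof}[Proof of Theorem \ref{mainthm} \eqref{mainthm3}]
Set $\B:=\B(K_X+\Delta/U)$. After enlarging $m$, we may assume that $m(K_X+\Delta)$ is
Cartier and has relative base locus $\B$. We run the program of Section \ref{step1}, using
at each step a semi-flip given by Theorem \ref{mainthm} \eqref{mainthm1}. By
Theorem \ref{term_thm}, it stops at a pair $(X^{\min},\Delta^{\min})$ whose log canonical
divisor is nef over $U$. This divisor is semiample over $U$ by Theorem \ref{gmm_thm} and
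\cite[Theorem 2]{HX}. This is (a). Each step preserves $R_k$ over $Z_i$, and hence over $U$,
for $k\leq m$. Together with Lemma \ref{section_lem}, this gives (c).

The composite $X\dashrightarrow X^{\min}$ is a negative map. For (b), it remains to show
that its domain $X^\circ$ equals $X\setminus\B$. If $x\in X^\circ$, then by (a) some local
section of $R(X^{\min}/U,\Delta^{\min})$ of positive degree does not vanish at $x$. So
$x\notin\B$ by Lemma \ref{section_lem}. Conversely, let $x\notin\B$, and suppose that $x$ is
in the domain of $X\dashrightarrow X_i$. Some local section of
$R_m(X/U,\Delta)=R_m(X_i/U,\Delta_i)$ does not vanish at $x$. Hence $x$ lies on no
$(K_{X_i}+\Delta_i)$-negative curve contracted over $U$, and $x\notin N_i$. By induction,
$x\in X^\circ$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ring_cor}]
Each $R(X^{\min}/U,\Delta^{\min})$ is finitely generated, by semiampleness. By
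Theorem \ref{mainthm} \eqref{mainthm3}, any finitely generated graded subalgebra of
$R(X/U,\Delta)$ is contained in $R(X^{\min}/U,\Delta^{\min})$ once $m$ is at least the degrees
of its generators. Both assertions follow.
\end{proof}

\end{document}
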